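\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumitem,hyperref}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\setenumerate[1]{leftmargin=*,label=(\roman*)}

\newcommand{\calR}{\mathcal{R}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\hdiff}{\mathrm{hdiff}}
\newcommand{\diff}{\mathrm{Diff}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\bord}{\Omega^{\mathrm{SO}}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\inn}{\mathrm{int}}
\newcommand{\too}{\longrightarrow}

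\begin{document}

\title[PSC-metrics on closed totally nonspin manifolds]{Spaces of positive scalar curvature metrics on closed totally nonspin manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed oriented manifold of dimension $d\ge6$ with fundamental group $\pi$. We show that the $k$-th homotopy group of its space of positive scalar curvature metrics, at any base point, has rank at least the $(d+k+1)$-st Betti number of $\pi$. Nothing is assumed about spin structures or about $\pi$. In every dimension $d\geq6$ this gives closed totally nonspin manifolds for which all of these homotopy groups are infinite. We also construct odd torsion classes and treat simply connected manifolds with boundary.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $\calR^+(M)$ be the space of metrics of positive scalar curvature (psc-metrics) on a compact manifold $M$, cylindrical near $\partial M$. If $M$ is spin, index theory detects many homotopy classes in this space \cite{HSS,BERW,ERW19}. If $M$ is \emph{totally nonspin}, that is, if its universal cover is not spin, no such index is available. Frenck \cite{Fr23} found nontrivial elements of $\pi_0$ and $\pi_1$ for totally nonspin manifolds with \emph{spin boundary}, by computing the index on the boundary. He also showed that Hitchin's metrics on the disc become isotopic inside a closed totally nonspin manifold. So the index-theoretic classes on the disc cannot be used to treat closed manifolds.

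In this article we replace real $K$-theory by the ordinary homology of the fundamental group. This gives detection results in all degrees, without a boundary and without a spin structure.

\begin{center}\emph{The manifold $M$ is always oriented and admits a psc-metric.}\end{center}

\subsection{Closed manifolds}

\begin{bigthm}\label{main:closed}
Let $M$ be a closed connected manifold of dimension $d\ge6$, let $\pi=\pi_1(M)$ and let $g\in\calR^+(M)$.
\begin{enumerate}
\item For every $k\ge0$ there is a map
\[\hdiff_g\colon\pi_k(\calR^+(M),g)\too H_{d+k+1}(\pi;\bbQ)\]
whose image spans the target. For $k\ge1$ it is a homomorphism, and it factors through $H_k(\calR^+(M);\bbQ)$.
\item The rational cohomology of every path component of $\calR^+(M)$ contains the free graded-commutative algebra on $\bigoplus_{k\ge1}H^{d+k+1}(\pi;\bbQ)$, with the $k$-th summand placed in degree $k$.
\item For $k\ge2$, the map $\hdiff_g$ vanishes on the image of the orbit map $\pi_k(\diff(M))\to\pi_k(\calR^+(M),g)$. Hence the $k$-th homotopy group of the observer moduli space also has rank at least $\dim H_{d+k+1}(\pi;\bbQ)$.
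\end{enumerate}
\end{bigthm}

The \emph{observer moduli space} is the quotient of $\calR^+(M)$ by the group of diffeomorphisms that fix a point and its tangent space.

\begin{rem}\label{rem:examples}
Every finitely presented group is the fundamental group of a closed totally nonspin psc-manifold of any dimension $d\ge6$. Indeed, multiply an oriented $4$-manifold with this group by $S^{d-4}$ and take the connected sum with $\mathbb{CP}^2\times S^{d-4}$.
\begin{enumerate}
\item For $\pi=\bbZ^r$ the rank of $\pi_k(\calR^+(M),g)$ is at least $\binom{r}{d+k+1}$. If $r\ge d+3$, then every component has cohomology in all even degrees, so none is homotopy equivalent to a finite-dimensional complex.
\item Let $\pi$ be the product of Thompson's group $F$, which has rational homology in every degree \cite{BG}, and Stallings' group, whose third rational homology is infinite-dimensional \cite{Sta}. Then $\calR^+(M)$ has infinitely many components, the abelianised fundamental group of each has infinite rank, and so does \emph{every} higher homotopy group.
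\end{enumerate}
\end{rem}

\begin{rem}[State of the art]
Kastenholz--Reinhold \cite{KR} found a closed totally nonspin $6$-manifold for which $\pi_0(\calR^+(M))$ is infinite. In dimension $4$, Seiberg--Witten theory detects higher homotopy groups \cite{AR}. We know of no earlier example of a nontrivial group $\pi_k(\calR^+(M))$, $k\ge1$, for a closed totally nonspin manifold of dimension at least $5$. The classes of \cite{BHSW} in the observer moduli space come from $B\diff(M)$ and do not lift to $\calR^+(M)$.

For spin manifolds, Ebert--Randal-Williams \cite{ERW19} detect rational group homology in $\pi_*(\calR^+(M))$ under the hypothesis that $\pi$ satisfies the injectivity part of the Baum--Connes conjecture. Theorem~\ref{main:closed} needs no such hypothesis, but it only sees the summand $H_{d+k+1}(\pi;\bbQ)$ of $\mathrm{KO}_{d+k+1}(B\pi)\otimes\bbQ$.
\end{rem}

\subsection{Manifolds with boundary}
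Let $\res\colon\calR^+(M)\to\calR^+(\partial M)$ be the restriction map. The next result is a counterpart of \cite[Theorem A]{Fr23}. It holds in all degrees, and the boundary may itself be totally nonspin.

\begin{bigthm}\label{main:boundary}
Let $M$ be a compact, simply connected, nonspin manifold of dimension $d\ge8$ with connected non-empty boundary, and let $\pi=\pi_1(\partial M)$. There is a $g\in\calR^+(M)$, with boundary metric $h$, such that for every $k\ge0$ the image of
\[\pi_k(\calR^+(M),g)\overset{\res}\too\pi_k(\calR^+(\partial M),h)\overset{\hdiff_h}\too H_{d+k}(\pi;\bbQ)\]
spans the target.
\end{bigthm}

\subsection{From obstructions to homotopy classes}
Both theorems come from a general principle: an obstruction to positive scalar curvature in dimension $d+k+1$ produces classes in $\pi_k$ in dimension $d$. To state it, we use Stolz's groups $R_m(\pi)$ and the maps
\[\pi^s_m(B\pi_+)\too\bord_m(B\pi)\overset{j}\too R_m(\pi)\overset{\sigma_g}\longleftarrow\pi_k(\calR^+(M),g),\qquad m=d+k+1,\]
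which are described in Section~\ref{sec:stolz}. The kernel of $j$ consists of the classes that have a psc-representative. We also write $j$ for its composition with the first map.

\begin{bigthm}\label{main:realisation}
Let $M$ be a closed, connected, totally nonspin manifold of dimension $d\ge6$, let $\pi=\pi_1(M)$ and let $g\in\calR^+(M)$. For every $k\ge0$, the image of $\sigma_g$ contains $j(\pi^s_{d+k+1}(B\pi_+))$. In particular, if some closed stably framed $(d+k+1)$-manifold over $B\pi$ is not oriented bordant over $B\pi$ to a psc-manifold, then $\pi_k(\calR^+(M),g)$ is nontrivial.
\end{bigthm}

The principle also yields torsion. The following is a family version of Schick's counterexample \cite{Sch} to the Gromov--Lawson--Rosenberg conjecture.

\begin{bigcor}\label{main:torsion}
Let $d\ge6$, let $k\ge1$ and let $q\geq3$ be odd. If $M$ is a closed connected $d$-manifold with fundamental group $\pi=\bbZ^{d+k-1}\times(\bbZ/q)^2$, then $\pi_k(\calR^+(M),g)$ contains an element of order $q$, for every $g$. If $M$ is spin, this element lies in the kernel of the index difference with values in $\mathrm{KO}_{d+k+1}(C^*\pi)$.
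\end{bigcor}

\begin{rem}
\begin{enumerate}
\item The families of metrics are built by the plus-construction method of \cite{BERW,ERW19}, which rests on \cite{GRW}. Our contribution is to identify them without index theory, by an invariant that survives gluing into an arbitrary oriented manifold.
\item For general $\pi$, Theorems~\ref{main:closed} and~\ref{main:boundary} use the recent preprint \cite{OAI}, quoted as Theorem~\ref{thm:inessential}. For free abelian $\pi$, the theorem of Schoen--Yau quoted as Theorem~\ref{thm:sy} suffices. Theorem~\ref{main:realisation} and Corollary~\ref{main:torsion} do not use \cite{OAI}.
\item We do not decide whether $\calR^+(M)$ is contractible for a closed \emph{simply connected} nonspin manifold of dimension at least $5$. Section~\ref{sec:concordance} explains why our invariants cannot settle this.
\end{enumerate}
\end{rem}

\section{Preliminaries}

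\subsection{Spaces of psc-metrics and surgery}
For $h\in\calR^+(\partial M)$ put $\calR^+(M)_h=\res^{-1}(h)$. We write $g_\tor$ for a torpedo metric on a disc. The following results are due to Chernysh \cite{Ch}; complete proofs are in \cite{EF}.

\begin{thm}\label{thm:chernysh}
Let $M$ be compact.
\begin{enumerate}
\item The map $\res$ is a Serre fibration.
\item Let $Y$ be compact, let $l\ge3$, and let $Y\times\bbR^l\hookrightarrow M$ be an open embedding that meets $\partial M$ in $\partial Y\times\bbR^l$ and respects collars. Let $g_Y+g_\tor$ be a psc-metric on $Y\times D^l$, with $g_Y$ cylindrical near $\partial Y$. The inclusion into $\calR^+(M)$ of the subspace of metrics that equal $g_Y+g_\tor$ on $Y\times D^l$ is a weak equivalence. If $Y$ is closed, the same holds for $\calR^+(M)_h$.
\end{enumerate}
\end{thm}

Suppose that $M'$ is obtained from $M^d$ by surgery on an $i$-sphere in the interior, where $2\le i\le d-3$. Let $M_\circ$ be their common part, and give its new boundary component a product $h_\circ$ of round metrics. By Theorem~\ref{thm:chernysh}, gluing in standard metrics gives weak equivalences
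\begin{equation}\label{eq:surgery}
\calR^+(M)_h\overset{\simeq}\longleftarrow\calR^+(M_\circ)_{h\amalg h_\circ}\overset{\simeq}\too\calR^+(M')_h.
\end{equation}
For $i\le1$ the left map is still a weak equivalence. If in addition $M$ has boundary, the same zig-zag exists with free boundary metrics, and it commutes with $\res$.

We need the following form of the existence theorem for right-stable metrics.

\begin{thm}[{\cite[Section 1.2]{ERW19}}]\label{thm:stable}
Let $U$ be a compact manifold of dimension at least $6$ such that $\partial U\hookrightarrow U$ is $2$-connected. There are $h_U\in\calR^+(\partial U)$ and $g_U\in\calR^+(U)_{h_U}$ with the following property. Whenever $U$ is a codimension $0$ submanifold of the interior of a compact manifold $M$, gluing in $g_U$ is a weak equivalence
\[\calR^+(M\setminus\inn(U))_{h_U\amalg h}\too\calR^+(M)_h.\]
\end{thm}

\subsection{Stolz's groups and the difference invariant}\label{sec:stolz}
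Fix a group $\pi$. In this subsection all manifolds are compact, oriented and equipped with a reference map to $B\pi$.

Following Stolz \cite{St}, consider pairs $(V,s)$, where $V$ is an $m$-manifold and $s\in\calR^+(\partial V)$. Two pairs $(V_0,s_0)$ and $(V_1,s_1)$ are \emph{equivalent} if there is a bordism $P$ from $\partial V_0$ to $\partial V_1$ such that
\begin{itemize}
\item[-] $s_0\amalg s_1$ extends to a psc-metric on $P$, and
\item[-] the closed manifold $V_0\cup P\cup(-V_1)$ is nullbordant over $B\pi$.
\end{itemize}
Under disjoint union, the equivalence classes form an abelian group $R_m(\pi)$. Closed manifolds define a homomorphism $j\colon\bord_m(B\pi)\to R_m(\pi)$. By definition, its kernel consists of the classes with a possibly disconnected psc-representative.

For a closed $(m-1)$-manifold $S$ and $s_0,s_1\in\calR^+(S)$, put
\[\delta(s_0,s_1)=\bigl[[0,1]\times S,\ s_0\amalg s_1\bigr]\in R_m(\pi).\]
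Isotopic metrics are concordant \cite{Ga}, so this class depends only on the isotopy classes of $s_0$ and $s_1$. Taking $P$ to be a union of cylinders shows that
\begin{equation}\label{eq:cocycle}
\delta(s_0,s_1)+\delta(s_1,s_2)=\delta(s_0,s_2).
\end{equation}
The next lemma takes the place of the additivity theorem for the index.

\begin{lem}\label{lem:local}
Let $S=A\cup_N C$ be cut along a closed hypersurface $N$. Let $h\in\calR^+(N)$, $a_0,a_1\in\calR^+(A)_h$ and $c\in\calR^+(C)_h$. Then $\delta(a_0\cup c,a_1\cup c)$ depends only on $A$, its reference map, $a_0$ and $a_1$.
\end{lem}

\begin{proof}
Let $H$ be a hexagon with a metric that has right angles at the corners and is a product near each side. After enlarging this metric by a constant factor, its product with $h$ is a psc-metric on $H\times N$. Along three alternate sides of $H$, attach the products of these sides with $(A,a_0)$, $(A,a_1)$ and $(C,c)$. The result is a psc-manifold $P$, cylindrical near its boundary. Up to the insertion of cylindrical necks, the boundary consists of
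\[(S,a_0\cup c),\qquad(S,a_1\cup c),\qquad\bigl(A\cup(-A),a_0\cup a_1\bigr).\]
As a manifold over $B\pi$, $P$ is $[0,1]\times S$ with the interior of a copy of $[\frac13,\frac23]\times A$ removed, corners being rounded. So $([\frac13,\frac23]\times A)\cup P\cup-([0,1]\times S)$ is a double, and hence nullbordant. Thus $\delta(a_0\cup c,a_1\cup c)$ is the class of $[\frac13,\frac23]\times A$ with boundary metric $a_0\cup a_1$.
\end{proof}

Let $E\to Z$ be a bundle of closed manifolds with a fibrewise psc-metric. Choose a metric on $Z$ and a connection, all data being cylindrical near $\partial Z$. If the metric on $Z$ is enlarged sufficiently, the submersion metric on $E$ has positive scalar curvature, and its isotopy class is independent of the choices.

Now let $M$ be a closed $d$-manifold and $g\in\calR^+(M)$. A map $u\colon Z\to\calR^+(M)$ from a closed $k$-manifold, which we may take to be smooth, yields in this way a metric $\hat u\in\calR^+(Z\times M)$. The constant map yields $\hat g$. We define
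\[\sigma_g(u)=\delta(\hat g,\hat u)\in R_{d+k+1}(\pi).\]
If $u$ extends over a nullbordism $Z'$ of $Z$, then both metrics extend over $Z'\times M$, and the closed manifold in the definition of equivalence bounds $[0,1]\times Z'\times M$. So $\sigma_g$ is a homomorphism on $\bord_k(\calR^+(M))$. Taking $Z=S^k$ defines it on $\pi_k(\calR^+(M),g)$.

If $M$ has boundary, $g\in\calR^+(M)_h$ and $u\colon Z\to\calR^+(M)_h$, we define $\sigma_g(u)$ by first gluing on $(-M,g)$. Lemma~\ref{lem:local}, with $A=Z\times M$, shows that any other psc-manifold closing up $M$ over $B\pi$ gives the same result. We obtain a propagation principle which holds regardless of spin structures.

\begin{cor}\label{cor:propagation}
Let $M'=M\cup C$, where the reference map of $M$ extends over $M'$, and let $c$ be a psc-metric on $C$ that matches $h$. Then $\sigma_{g\cup c}(u\cup c)=\sigma_g(u)$. In particular, the equivalences \eqref{eq:surgery} preserve $\sigma$ if the reference maps of $M$ and $M'$ agree on $M_\circ$.\qed
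\end{cor}

\begin{lem}\label{lem:bundle}
Let $E\to Z$ be a bundle of closed $d$-manifolds over a closed $(k+1)$-manifold. Let $D\subset Z$ be a disc over which $E$, with its reference map, is the product $D\times M$. Suppose that $E$ has a fibrewise psc-metric over $Z\setminus\inn(D)$ whose restriction to $\partial D$ is $u\colon S^k\to\calR^+(M)$. Then $\sigma_g(u)=\pm j[E]$.
\end{lem}

\begin{proof}
The metric $\hat g$ extends over $D\times M$, so $\sigma_g(u)=\pm[D\times M,\hat u]$. The metric $\hat u$ extends over the rest of $E$, so this class is $\pm j[E]$.
\end{proof}

Here and below, signs depend only on the dimensions and on orientation conventions.

\subsection{Obstructions to positive scalar curvature}

\begin{thm}[{\cite{OAI}}]\label{thm:inessential}
If a closed connected oriented manifold $V$ admits a psc-metric, then its fundamental class maps to zero in $H_*(B\pi_1(V);\bbQ)$.
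\end{thm}

\begin{thm}[{\cite[Section 2]{SY}}]\label{thm:sy}
If a closed oriented manifold $V$ of dimension $m\ge3$ admits a psc-metric and $a_1,\dots,a_{m-2}\in H^1(V;\bbZ)$, then the class $(a_1\cup\dots\cup a_{m-2})\cap[V]\in H_2(V;\bbZ)$ is a sum of spherical classes.
\end{thm}

Let $\tau\colon\bord_m(B\pi)\to H_m(\pi;\bbQ)$ be the Thom homomorphism. Every map from a connected manifold $V$ to $B\pi$ factors through $B\pi_1(V)$, so Theorem~\ref{thm:inessential} says that $\ker j\subset\ker\tau$. For $\pi=\bbZ^r$ and $m\ge3$ this also follows from Theorem~\ref{thm:sy}, since $H^*(\bbZ^r)$ is generated in degree one. We can therefore choose a linear map
\[\ell\colon R_m(\pi)\otimes\bbQ\too H_m(\pi;\bbQ)\qquad\text{with}\qquad\ell\circ j=\tau.\]
We define the \emph{homological difference} by $\hdiff_g=\ell\circ\sigma_g$. It depends on $\ell$, but every class that we evaluate it on lies in the image of $j$, where $\ell$ is determined.

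\subsection{The action of $\diff_\partial(W)$ and moduli spaces}

\begin{thm}[{\cite[Theorem E]{ERW22}}]\label{thm:abelian}
Let $W$ be a compact manifold of dimension at least $6$ such that $\partial W\hookrightarrow W$ is $2$-connected, and let $h\in\calR^+(\partial W)$. The pullback action
\[\pi_0(\diff_\partial(W))\too\pi_0\bigl(\mathrm{hAut}(\calR^+(W)_h)\bigr)\]
has abelian image.
\end{thm}

Let $X$ be a connected complex and let $\theta$ be the tangential structure $B\Spin(2n)\times X\to B\mathrm{O}(2n)$. Its Madsen--Tillmann spectrum is $MT\theta=MT\Spin(2n)\wedge X_+$. For a compact connected $\theta$-manifold $W^{2n}$ with non-empty connected boundary, put
\[L=([0,1]\times\partial W)\#(S^n\times S^n),\qquad W_r=W\cup\underbrace{L\cup\dots\cup L}_{r}.\]
Let $\calM_r$ be the component containing $W_r$ of the moduli space of $\theta$-manifolds with boundary $\partial W$. It classifies smooth $W_r$-bundles with a fibrewise $\theta$-structure, trivialised along the boundary. Gluing on $L$ defines maps $\calM_r\to\calM_{r+1}$, whose telescope we denote by $\calM_\infty$.

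\begin{thm}[{\cite[Theorem 1.5]{GRW}}]\label{thm:grw}
If $2n\ge6$ and the structure map $W\to B\Spin(2n)\times X$ is $n$-connected, then the Pontrjagin--Thom map $\alpha\colon\calM_\infty\to\Omega_0^\infty MT\theta$ is acyclic.
\end{thm}

We use three standard facts about an acyclic map $\alpha\colon B\to B'$; see \cite{HH}.
\begin{itemize}
\item[-] The kernel of $\pi_1(\alpha)$ is perfect, and every map out of $B$ that kills this kernel factors through $\alpha$ up to homotopy.
\item[-] Homotopy pullbacks of $\alpha$ are acyclic.
\item[-] The map $\alpha$ induces isomorphisms in every generalised homology theory.
\end{itemize}

\section{Proofs of the main results}

\noindent We write $Q=\Omega^\infty\Sigma^\infty$, so that $\pi_k(\Omega^{d+1}Q(X_+))=\pi^s_{d+k+1}(X_+)$. All the results of the introduction are deduced from the following theorem.

\begin{thm}\label{thm:construction}
Let $M$ be a compact manifold of dimension $d\ge6$ with a reference map $f\colon M\to B\pi$, and let $g\in\calR^+(M)_h$. Let $X$ be a finite connected complex with $2$-skeleton $K$. Let $\kappa\colon K\to M$ be a map such that $\kappa^*TM$ is trivial, and let $\phi\colon X\to B\pi$ extend $f\circ\kappa$. Then there is a based map
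\[\rho\colon\Omega^{d+1}Q(X_+)\too(\calR^+(M)_h,g)\]
such that $\sigma_g(\rho_*x)=\pm j(\phi_*x)$ for all $k\ge0$ and all $x\in\pi^s_{d+k+1}(X_+)$.
\end{thm}

\begin{proof}
\emph{Step 1: Reduction to a thickening.}
By general position we may assume that $\kappa$ embeds a simplicial model of $K$ in the interior of $M$. Let $U$ be a smooth regular neighbourhood of the image. It is parallelisable, and $\partial U\hookrightarrow U$ is $(d-3)$-connected. Let $h_U$ and $g_U$ be as in Theorem~\ref{thm:stable}. Then $g$ is isotopic to $g_U\cup c$ for some metric $c$ on the complement of $U$. By Corollary~\ref{cor:propagation}, it suffices to prove the theorem for $U$ with base point $g_U$. Steps 2 to 4 do this for $d=2n$.

\emph{Step 2: Surgery.}
A spin structure and the map $U\simeq K\subset X$ form a $\theta$-structure on $U$. Its structure map $U\to B\Spin(2n)\times X$ is $2$-connected. The target has finite skeleta, so finitely many interior $\theta$-surgeries on $i$-spheres, with $2\le i\le n-1$, turn $U$ into a manifold $W$ whose structure map is $n$-connected.

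The inclusion $\partial W\hookrightarrow W$ is still $2$-connected. Indeed, each surgery first removes cells of dimension at least $2n-i\ge4$ and then attaches cells of dimension at least $3$. For the same reason, all $\partial W_r\hookrightarrow W_r$ are $2$-connected.

Give $W$ the reference map induced by $\phi$. Since $i\le d-3$, the equivalences \eqref{eq:surgery} identify $\calR^+(U)_{h_U}$ with
\[F\coloneqq\calR^+(W)_{h_U},\]
and they preserve $\sigma$. Let $g_W\in F$ correspond to $g_U$. It remains to construct $\rho$ with target $(F,g_W)$.

\emph{Step 3: The map $\rho$.}
The manifold $L$ is obtained from a cylinder by surgery on an $(n-1)$-sphere. Let $g_L\in\calR^+(L)_{h_U\amalg h_U}$ correspond to the cylinder metric under \eqref{eq:surgery}. Gluing on a cylinder is a weak equivalence. Hence, by \eqref{eq:surgery} again, so is the map $\calR^+(W_r)_{h_U}\to\calR^+(W_{r+1})_{h_U}$ that glues on $g_L$.

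Let $T_r\to\calM_r$ be the bundle whose fibre over a manifold is its space of psc-metrics with boundary value $h_U$. Gluing on $(L,g_L)$ gives maps $T_r\to T_{r+1}$ over $\calM_r\to\calM_{r+1}$, and these are weak equivalences on fibres. The telescope $T\to\calM_\infty$ therefore has homotopy fibre $F$. It is classified by a map $\calM_\infty\to B\mathrm{hAut}(F)$, where $F$ is replaced by a CW complex if necessary.

By Theorem~\ref{thm:abelian}, this map has abelian image on $\pi_1(\calM_r)$ for every $r$, and so on $\pi_1(\calM_\infty)$. It thus kills the perfect group $\ker\pi_1(\alpha)$ and factors through the acyclic map $\alpha$ of Theorem~\ref{thm:grw}. We obtain a fibration $T^+\to\Omega_0^\infty MT\theta$ with fibre $F$ whose pullback along $\alpha$ is $T$. The map $T\to T^+$ is acyclic.

The inclusion of the bottom cell $S^{-d}\to MT\Spin(d)$ and the fibre transport at $g_W$ define
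\[\rho\colon\Omega^{d+1}Q(X_+)\too\Omega^{\infty+1}MT\theta\too F.\]

\emph{Step 4: Computing $\sigma$.}
View $x\in\pi^s_{d+k+1}(X_+)$ as a map $S^{k+1}\to\Omega_0^\infty MT\theta$, and let $u\colon S^k\to F$ represent $\rho_*x$. By the definition of the fibre transport, $x$ lifts to a map
\[\tilde x\colon(D^{k+1},S^k)\too(T^+,F)\]
with boundary value $u$. Since $\bord_{k+1}(T,F)\to\bord_{k+1}(T^+,F)$ is an isomorphism, $\tilde x$ is bordant to a map $(Z_0,\partial Z_0)\to(T,F)$. We attach to $Z_0$ the part of this bordism that lies in $F$. After that, $\partial Z_0=S^k$, the boundary value is $u$, and $Z_0\cup(-D^{k+1})\to T^+$ is nullbordant.

Put $Z=Z_0\cup(-D^{k+1})$. Map it to $\calM_\infty$ by projecting $Z_0\to T$ and by sending the disc to the base point. Projecting the nullbordism to $\Omega_0^\infty MT\theta$ shows that
\begin{equation}\label{eq:bordant}
\alpha_*[Z\to\calM_\infty]=[S^{k+1},x]\in\bord_{k+1}(\Omega_0^\infty MT\theta).
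\end{equation}
In particular, $Z$ is nullbordant.

By compactness these maps can be pushed into a finite stage $r$. There they classify a smooth $W_r$-bundle over $Z$ with a fibrewise $\theta$-structure. It is trivial over the disc, and over $Z_0$ it has a fibrewise psc-metric which restricts on $S^k$ to $u\cup g_L\cup\dots\cup g_L$. Close up every fibre with a fixed copy of $-W_r$, carrying the metric $g_W\cup g_L\cup\dots\cup g_L$. This gives a bundle $E\to Z$ of closed manifolds with a map $E\to X\to B\pi$. Corollary~\ref{cor:propagation} and Lemma~\ref{lem:bundle} show that
\[\sigma_{g_W}(u)=\pm j[E].\]

It remains to identify $[E]$. Consider the composition
\[\bord_{k+1}(\Omega^\infty MT\theta)\too\bord_{k+1}(MT\theta)\cong\bord_{d+k+1}(B\Spin(d)\times X)\too\bord_{d+k+1}(B\pi)\]
of the stabilisation map, the Thom isomorphism and the map induced by $\phi$. By the Pontrjagin--Thom construction, it sends the class of a bundle of closed $\theta$-manifolds to the class of its total space. It also sends $[S^{k+1},x]$ to $\pm\phi_*x$.

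The map $\alpha|_Z$ is the Pontrjagin--Thom map of $E$ up to translation by a constant. Such a translation changes the image by the product of $[Z]=0$ with a fixed class. Hence \eqref{eq:bordant} gives $[E]=\pm\phi_*x$. This proves the theorem for even $d$.

\emph{Step 5: Odd dimensions.}
Let $d\ge7$ be odd and put $N=\partial U$. The map $\kappa\colon K\to U$ is homotopic to a map into $N$. The pullback of $TN$ to $K$ is stably trivial, and hence trivial. The even case therefore gives a map
\[\rho_N\colon\Omega^dQ(X_+)\too(\calR^+(N),h_U).\]
Fixing the metric $h_U$ at one end of $[0,1]\times N$ and restricting to the other end defines a fibration over $\calR^+(N)$, by Theorem~\ref{thm:chernysh}~(i). Let $\rho$ be the composition of $\Omega\rho_N$ with its fibre transport and with gluing on $g_U$:
\[\Omega^{d+1}Q(X_+)\too\Omega\calR^+(N)\too\calR^+([0,1]\times N)_{h_U\amalg h_U}\too\calR^+(U)_{h_U}.\]

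Represent $(\rho_N)_*x\in\pi_{k+1}(\calR^+(N),h_U)$ by a smooth map $v\colon S^k\times[0,1]\to\calR^+(N)$ that equals $h_U$ outside the interior of a disc $D\subset S^k\times(0,1)$. For $k=0$ the disc lies over the point of $S^0$ that is not the base point. The fibre transport sends $v$ to the family of metrics
\[\lambda^2dt^2+v(z,t),\qquad z\in S^k,\]
with $\lambda$ large and the interval reparametrised to restore the collars. Indeed, running through the initial segments of the paths $v(z,\cdot)$ provides the required lift \cite{Ga}.

So on $S^k\times[0,1]\times N$, the two metrics that define $\sigma(\rho_*x)$ are $\lambda^2b+h_U$ and $\lambda^2b+v$, where $b$ is the product metric on $S^k\times[0,1]$. For large $\lambda$, their isotopy classes do not change if we deform $b$, away from the two ends, to a metric that is cylindrical near $\partial D$. The two metrics then differ only inside $A=D\times N$.

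The same piece $A$, with the same two metrics, occurs in $S^{k+1}\times N$ when we compute $\sigma_{h_U}((\rho_N)_*x)$. Lemma~\ref{lem:local} now gives
\[\sigma_{g_U}(\rho_*x)=\pm\sigma_{h_U}((\rho_N)_*x)=\pm j(\phi_*x).\qedhere\]
\end{proof}

To apply Theorem~\ref{thm:construction} we need a supply of complexes $K$ and $X$.

\begin{lem}\label{lem:frames}
Let $M$ be closed and connected, with $\dim M\ge3$ and $\pi=\pi_1(M)$. There are a finite connected $2$-complex $K$ and a map $\kappa\colon K\to M$ such that $\kappa^*TM$ is trivial and, for $\Gamma=\pi_1(K)$, the map
\[\pi^s_*(B\Gamma_+)\too\pi^s_*(B\pi_+)\]
is an isomorphism after inverting $2$. If $M$ is totally nonspin, then $\Gamma\cong\pi$.
\end{lem}

\begin{proof}
Let $K$ be the $2$-skeleton of a triangulation of the oriented orthonormal frame bundle of $M$, and let $\kappa$ be the projection. Then $\kappa^*TM$ is trivial, and there is an exact sequence
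\[\pi_2(M)\overset{w_2}\too\bbZ/2\too\Gamma\too\pi\too1.\]
So $B\Gamma\to B\pi$ is an isomorphism on homology with coefficients in $\bbZ[\frac12]$. If $M$ is totally nonspin, the first map in the sequence is surjective.
\end{proof}

We build $B\Gamma$ from $K$ by attaching cells of dimension at least $3$. Any finite set of classes in $\pi^s_*(B\Gamma_+)$, together with finitely many relations among them, is then carried by a finite subcomplex $X$ with $2$-skeleton $K$.

\begin{proof}[Proof of Theorem~\ref{main:realisation}]
Here $\Gamma\cong\pi$. Every class in $\pi^s_{d+k+1}(B\pi_+)$ comes from a finite complex $X$ as above, and Theorem~\ref{thm:construction} applies to it and to its negative. The last assertion follows because $\sigma_g$ vanishes on the trivial element.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:closed}]
Put $m=d+k+1$.

(i) By Theorem~\ref{thm:construction},
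\begin{equation}\label{eq:hdiff}
\hdiff_g(\rho_*x)=\pm\tau(\phi_*x)\qquad\text{for all }x\in\pi^s_m(X_+).
\end{equation}
By Serre's theorem and Lemma~\ref{lem:frames}, we have $\pi^s_m(B\Gamma_+)\otimes\bbQ\cong H_m(\pi;\bbQ)$. So the classes \eqref{eq:hdiff} span $H_m(\pi;\bbQ)$ as $X$ and $x$ vary.

The map $\hdiff_g$ is the composition of the Hurewicz map with
\[H_k(\calR^+(M);\bbQ)\cong\pi^s_k(\calR^+(M)_+)\otimes\bbQ\too\bord_k(\calR^+(M))\otimes\bbQ\overset{\ell\circ\sigma_g}\too H_m(\pi;\bbQ).\]
This proves the remaining claims.

(ii) Dualising the last display assigns to each $\xi\in H^{d+k+1}(\pi;\bbQ)$ a class $\tilde\xi\in H^k(\calR^+(M);\bbQ)$. Let $\xi_1,\dots,\xi_s$ be homogeneous and linearly independent, with $k\ge1$ for each of them. Choose $X$ so large that their pullbacks to $X$ are still independent.

The base point component of $\Omega^{d+1}Q(X_+)$ is a connected infinite loop space of finite type. Its rational cohomology is therefore a free graded-commutative algebra. By \eqref{eq:hdiff}, the classes $\rho^*\tilde\xi_i$ are linearly independent as functionals on its homotopy groups. Decomposable classes vanish on spheres, so the $\rho^*\tilde\xi_i$ are independent modulo decomposables. They thus generate a free graded-commutative subalgebra, and so do the restrictions of the $\tilde\xi_i$ to the component of $g$.

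(iii) Let $k\ge2$ and let $\psi\colon S^k\to\diff(M)$ be a based map. Let $E_\psi\to S^{k+1}$ be the bundle obtained by clutching along $\psi$. Its fundamental group is $\pi$, and we use its classifying map as the reference map. Over one hemisphere we put the constant metric $g$. Lemma~\ref{lem:bundle}, with $D$ the other hemisphere, gives $\sigma_g(\psi^*g)=\pm j[E_\psi]$. Hence
\[\hdiff_g(\psi^*g)=\pm\tau[E_\psi].\]
This is zero, because Kastenholz--Reinhold \cite{KR} proved that a closed oriented manifold which fibres over a sphere of dimension at least $3$ is rationally inessential.

Finally, the diffeomorphisms that fix a point and its tangent space act freely on $\calR^+(M)$, and the quotient map is a fibration \cite{BHSW}. By its long exact sequence, $\hdiff_g$ descends to the image of $\pi_k(\calR^+(M),g)$ in the $k$-th homotopy group of the observer moduli space.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main:torsion}]
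Put $m=d+k+1$ and $G=(\bbZ/q)^2$. Since $q$ is odd, the Hurewicz map identifies the odd torsion of $\pi_2^s(BG)$ with $H_2(G;\bbZ)\cong\bbZ/q$. Let $z$ be a generator. Its product with the framed torus $T^{m-2}$ is a class $y\in\pi^s_m(B\pi_+)$ with $qy=0$.

Suppose that $j(ly)=0$, so that $ly$ is represented by a psc-manifold over $B\pi=T^{m-2}\times BG$. Cap its fundamental class with the $m-2$ coordinate classes of the torus and project to $BG$. The result is $\pm lz\in H_2(G;\bbZ)$. It vanishes by Theorem~\ref{thm:sy}, because $BG$ is aspherical. So $q$ divides $l$, and $j(y)$ has order $q$.

By Lemma~\ref{lem:frames}, $y=\phi_*x$ for a suitable finite complex $X$ and a class $x\in\pi^s_m(X_+)$ with $qx=0$. For $k\ge1$, both $\rho_*$ and $\sigma_g$ are homomorphisms. Hence $\rho_*x$ has order exactly $q$.

The group $\mathrm{KO}_m(C^*\pi)$ is a finite sum of real and complex $K$-groups of a point. It has no odd torsion, which proves the last assertion.
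\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:boundary}]
Put $N=\partial M$ and $e=d-1\ge7$, and let $f\colon N\to B\pi$ be the classifying map. The idea is to run a tube through the interior from an essential region of $N$ to a disc in $N$. The family of metrics is then placed on this tube.

Let $\kappa\colon K\to N$ be given by Lemma~\ref{lem:frames}. Let $U_0\subset\bbR^{e-2}$ be a regular neighbourhood of an embedded copy of $K$, and put $Y=\partial U_0$. Since $\kappa^*TN$ is trivial, immersion theory and general position give an orientation-preserving embedding $U_0\times D^2\hookrightarrow N$ homotopic to $\kappa$. It restricts to an embedding
\[\iota_0\colon Y\times D^3\hookrightarrow N.\]
Since $Y\times D^3\subset\bbR^e$, there is also an orientation-reversing embedding $\iota_1$ of $Y\times D^3$ into a disc in $N$ that is disjoint from the image of $\iota_0$.

Push both copies of $Y$ into the collar of $M$. Remove tubular neighbourhoods $Y\times D^4$ of them and glue in $Y\times[0,1]\times S^3$. The resulting oriented manifold $M'$ has boundary $N$ and is oriented cobordant to $M$ relative to $N$. It admits a psc-metric by Theorem~\ref{thm:chernysh}~(ii).

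By construction $M'$ contains a tube $Y\times[0,1]\times D^3$, which runs through the new handle and meets $N$ exactly in $\iota_0\amalg\iota_1$. Apply Theorem~\ref{thm:chernysh}~(ii) to its core $Y\times[0,1]$. We get a metric $g'\in\calR^+(M')$ that equals $g_0+dt^2$ on the tube, where $g_0=g_Y+g_\tor$. Let $h=\res(g')$.

The map $Y\to U_0\simeq K$ is $(e-5)$-connected, and hence $2$-connected, so it has a section up to homotopy. Theorem~\ref{thm:construction} therefore applies to $Y\times D^3$, with base point $g_0$ and reference map $f\circ\iota_0$. Given $X$ and $x\in\pi^s_{d+k}(X_+)$, it provides a family $u$ of psc-metrics on $Y\times D^3$, indexed by $S^k$ and with fixed boundary value, such that
\[\sigma_{g_0}(u)=\pm j(\phi_*x).\]
Replace $g_0+dt^2$ by $u+dt^2$ on the tube. This defines a class $u'\in\pi_k(\calR^+(M'),g')$.

The family $\res(u')$ differs from $h$ only on the images of $\iota_0$ and $\iota_1$. By \eqref{eq:cocycle} and Lemma~\ref{lem:local}, $\sigma_h(\res(u'))$ is the sum of a contribution from each. The first is $\pm j(\phi_*x)$. As $f\circ\iota_1$ is nullhomotopic, the second is obtained from the first, up to sign, by composing all reference maps with a constant self-map of $B\pi$. It is thus $j$ of a class with constant reference map, and $\ell$ kills it. Hence
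\[\hdiff_h(\res(u'))=\pm\tau(\phi_*x).\]
As before, these classes span $H_{d+k}(\pi;\bbQ)$.

It remains to pass from $M'$ to $M$, which we do as in \cite{GL}. Take an oriented cobordism between them, relative to $N$. By interior surgeries we make it simply connected and kill the kernel of $w_2$ on its second homotopy group. Since $M$ is simply connected and nonspin, its inclusion into the cobordism is then $2$-connected. So $M$ is obtained from $M'$ by interior surgeries of codimension at least $3$; see \cite{EF}. The zig-zags \eqref{eq:surgery} with free boundary metrics carry $g'$ and all the classes $u'$ to $\calR^+(M)$, and they commute with $\res$. We take $g$ to be the image of $g'$.
\end{proof}

\section{Concordance classes of psc-metrics}\label{sec:concordance}

\noindent Call a family $u\colon S^k\to\calR^+(M)$ on a closed manifold \emph{null-concordant} if $\hat u$ extends to a psc-metric on $D^{k+1}\times M$. Nullhomotopic families are null-concordant. For $k=0$ the condition says that two metrics are concordant.

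The next result shows that our families stay nontrivial in this weaker sense. It also shows that, rationally, no larger part of $R_m(\pi)$ comes from closed manifolds.

\begin{prop}\label{prop:concordance}
Let $M$, $\pi$ and $g$ be as in Theorem~\ref{main:closed}, and put $m=d+k+1$.
\begin{enumerate}
\item If $u$ is null-concordant, then $\hdiff_g(u)=0$.
\item The map $\ell$ restricts to an isomorphism $j(\bord_m(B\pi))\otimes\bbQ\cong H_m(\pi;\bbQ)$. The classes $\sigma_g(\rho_*x)$ span this subspace of $R_m(\pi)\otimes\bbQ$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Apply the argument of Lemma~\ref{lem:bundle} to the double of $D^{k+1}\times M$, which is nullbordant over $B\pi$.

(ii) We have $\bord_*(B\pi)\otimes\bbQ\cong\bord_*\otimes H_*(\pi;\bbQ)$. By Thom's computation of $\bord_*\otimes\bbQ$, the kernel of $\tau$ is rationally spanned by products with a factor $\mathbb{CP}^{2i}$, $i\ge1$. These admit psc-metrics, so $j$ and $\tau$ have the same rational kernel. As $\tau$ is rationally surjective, the first claim follows. The second follows from \eqref{eq:hdiff}.
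\end{proof}

For totally nonspin $M$ the oriented groups are the relevant ones: Stolz \cite{St} shows that $\delta(g,-)$ identifies the set of concordance classes of psc-metrics on $M$ with $R_{d+1}(\pi)$. This suggests the following question.

\begin{question}
Let $M$ be a closed totally nonspin manifold of dimension $d\ge6$. Is
\[\hdiff_g\colon\pi_k(\calR^+(M),g)\otimes\bbQ\too H_{d+k+1}(\pi;\bbQ)\]
an isomorphism for all $k\ge2$?
\end{question}

\begin{rem}
Theorem~\ref{main:closed} proves the surjectivity half of this question. Injectivity is open, already for simply connected $M$. In that case every class in $\bord_m$ with $m>0$ has a psc-representative \cite{GL}, so $j=0$ and Theorem~\ref{main:realisation} gives no information. A nontrivial class there would have to be detected by a psc-metric that bounds no oriented psc-manifold although the underlying manifold bounds, or by an invariant that is not a concordance invariant.
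\end{rem}

\end{document}
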